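\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ds}{\mathcal{D}_{\mathrm{soft}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ep}{\epsilon}
\newcommand{\soft}{\mathbf{1}_{\{\rho<1\}}}
\DeclareMathOperator{\tr}{tr}

\title[Collapse of a relativistic liquid body]{On the gravitational collapse of a relativistic liquid body above the maximal mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_*$ be the largest mass of a static star made of the stiffest liquid allowed by causality. We prove that a spherically symmetric liquid body of mass $M>M_*$ collapses entirely to a black hole, provided that it exists and remains liquid for all retarded time. This holds for every causal equation of state, for arbitrary initial velocity and in the presence of shocks, and the threshold is sharp. For the stiffest liquid, Christodoulou's hard phase, we also prove that naked singularities do not form from any initial data while the pressure is nonnegative. Hence every spherical hard body of mass $M>M_*$ either cavitates or reaches its Schwarzschild radius in finite proper time.
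\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A self-gravitating perfect fluid with energy density $\rho$, pressure $p$ and unit timelike velocity $U$ satisfies the Einstein--Euler equations
\begin{equation}\label{EE}
 \mathrm{Ric}_{\mu\nu}-\tfrac12\,\mathrm{Scal}\,g_{\mu\nu}=2T_{\mu\nu},\qquad
 \nabla^\mu T_{\mu\nu}=0,\qquad T_{\mu\nu}=(\rho+p)U_\mu U_\nu+pg_{\mu\nu}.
\end{equation}
We have absorbed a factor $4\pi$ into $\rho$ and $p$. The fluid is a \emph{liquid} if its pressure vanishes at a positive density $\rho_0$, and we choose the unit of length so that $\rho_0=1$. If sound is not faster than light, $0\le dp/d\rho\le1$, then
\begin{equation}\label{liquid}
 0\le p\le\rho-1 .
\end{equation}
The extreme case $p=\rho-1$ is the \emph{hard phase}. In Christodoulou's two-phase model of stellar collapse \cite{C95}, hard matter whose pressure would become negative turns into dust of density $\rho<1$, the \emph{soft phase}. We call this cavitation. To include it we assume only
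\begin{equation}\label{matter}
 \rho\ge0,\qquad 0\le p\le\max(\rho-1,0).
\end{equation}
The pressure need not be a function of the density.

We consider spherically symmetric solutions in the region which can be seen from infinity. In Bondi coordinates the metric is
\begin{equation}\label{bondi}
 g=-G^2x\,du^2-2G\,du\,dr+r^2d\Omega^2,\qquad x=1-\frac{2m}{r}>0,\quad G>0,
\end{equation}
for $0\le u<u_+$ and $r\ge0$. A \emph{body of mass $M$ and radius at most $R_0$} is a weak solution of \eqref{EE} of this form with $m(u,0)=0$, and with $m=M$ and $G=1$ for $r\ge R_0$. We require $m$ and $G$ to be locally Lipschitz and $T$ to be locally bounded, so shocks and phase boundaries are allowed; see Section~\ref{sec:eqs}. The surface of the body, its history and the soft part of its history are
\[
 R(u)=\min\{r:m(u,r)=M\},\qquad \D=\{r<R(u)\},\qquad \Ds=\D\cap\{\rho<1\}.
\]
We write $|\D|$ for the spacetime volume. If \eqref{liquid} holds in $\D$, then $\Ds$ is empty and one can take $R_0=\sqrt3$. The coordinate $u$ is the retarded time of distant observers. Thus $u_+=\infty$ means that they never see a singularity, which is the statement of weak cosmic censorship.

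The static bodies in the hard phase are called \emph{hard stars} \cite{FS}. Let $M_*$ be the supremum of their masses. This is the Oppenheimer--Volkoff limit \cite{OV} of the hard phase, and it is the causal bound of Rhoades and Ruffini \cite{RR} for a star without envelope. Numerically $M_*\approx0.302$, or about $4.1$ solar masses when $\rho_0$ is the nuclear saturation density \cite{LP}. We do not use this value.

Since \cite{OV,OS} it has been expected that a star which is too heavy to be in equilibrium must collapse. The absence of equilibria does not imply this, because the star might pulsate forever, supported by its kinetic energy. Our main result excludes that possibility.

\begin{theorem}\label{main}
Let $M>M_*$. Every body of mass $M$ and radius at most $R_0$ which satisfies \eqref{matter} obeys
\begin{equation}\label{mainest}
 \int_0^{u_+}G(u,0)\,du+\int_0^{u_+}\Big(1-\frac{2M}{R(u)}\Big)du+|\D|\le C\big(1+|\Ds|\big),
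\end{equation}
where $C$ depends only on $M$, $R_0$ and $\inf_r x(0,r)$. If $u_+=\infty$ and $|\Ds|<\infty$, then the whole body collapses to a black hole: its center reaches the event horizon $u=\infty$ in finite proper time, and
\[
 R(u)\to2M\qquad\text{as }u\to\infty .
\]
For every $0<M\le M_*$ these conclusions fail for a hard star of mass $M$.
\end{theorem}

The first term in \eqref{mainest} is the proper time at the center. For a liquid, the theorem therefore bounds the visible lifetime of the body in terms of its initial data. No trapped surface and no inward motion is assumed.

Theorem~\ref{main} leaves open whether $u_+=\infty$. For the hard phase we answer this question as well. The initial data and the solutions in the next statement are defined in Section~\ref{sec:hard}. There is no smallness or genericity assumption.

\begin{theorem}\label{hard}
Consider spherically symmetric initial data of mass $M$ for the free boundary problem for the hard phase. Suppose that the pressure of the maximal solution does not become negative. Then $u_+=\infty$. If moreover $M>M_*$, then the surface reaches $r=2M$ in finite proper time.
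\end{theorem}

Let us say what is not proved. We do not construct weak solutions for general equations of state, and we do not decide which data cavitate. The threshold $M_*$ is sharp for the class \eqref{liquid} and for the hard phase. A given softer liquid has a smaller maximal static mass, and we make no claim between that mass and $M_*$.

Local existence for a relativistic liquid body was proved by Kind and Ehlers \cite{KE} in spherical symmetry, by Oliynyk \cite{O} and by Ginsberg and Lindblad \cite{GL} in a fixed spacetime, and by Miao and Shahshahani \cite{MS} and Hao, Huo and Miao \cite{HHM} for the coupled equations. The work on long times has mostly concerned perturbations of equilibria. Fournodavlos and Schlue \cite{FS} proved linear stability of small hard stars, and Hao and Miao \cite{HM} proved nonlinear instability at large central density. Had\v zi\'c and Lin \cite{HL} and Hao and Xu \cite{HX} proved that linear stability can change only at extrema of the mass.

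Collapse is known for dust \cite{OS}, and black holes or trapped surfaces are known to form from specially prepared ingoing data \cite{AKR,BL}. For Newtonian stars above the Chandrasekhar mass, see Chen and Lin \cite{CL}. We know of no earlier result in general relativity in which the mass alone forces collapse. Naked singularities do form for soft fluids \cite{GHJ} and for the scalar field \cite{C94}, where they are known to be nongeneric \cite{C99}. The hard phase is a scalar field with timelike gradient, and Theorem~\ref{hard} shows that this constraint removes them altogether.

We now describe the proofs.

\subsection{The virial identity}
For two functions $B(r,m)$ and $S(r,m)$ we consider the current
\[
 \cJ^a=\frac1x\big(2r^3B\,T^{ab}\nabla_br-S\,\nabla^ar\big).
\]
By the field equations its divergence is an algebraic expression $-\cH$ in $r$, $m$ and the fluid variables. We look for $B>0$ and $S$ such that $\cH\ge0$ for \emph{every} state of the liquid, while $S<0$ when $m$ is slightly larger than $M_*$. The flux of $\cJ$ through the inner part of the outgoing cones then decreases at a definite rate. This flux is bounded below by a negative multiple of the logarithm of the redshift, so the redshift grows exponentially.

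Virial arguments for fluids are classical, see for example \cite{S}. With $B=1$ our identity is a time dependent form of the one behind Andr\'easson's bound on $2m/r$ for static bodies \cite{A}. The function $S$ plays the role of a value function in optimal control, which is the method used for static stars in \cite{RR}.

\subsection{The multiplier}
For the threshold to be sharp, $\cH$ must vanish on the heaviest hard star. This forces $rB$ to agree on that star with its neutral mode of pulsation. We extend $B$ linearly in $m$, which produces a positive square in $\cH$, and we determine $S$ by two explicit ordinary differential equations in $m$. One corresponds to hard matter and the other to dust. The signs are then checked by hand, using rough bounds on the heaviest star which are proved in Appendix~\ref{app:star}.

\subsection{The continuation argument}
In the hard phase the velocity potential $\phi$ is a time function, and it equals proper time on the surface. It is therefore monotone and bounded for bounded $u$, so its oscillation tends to zero in the past of a first visible singularity. A sign in the wave equation converts this into smallness of the scale invariant quantity $r\pa_r\phi$. Smallness of this kind implies regularity, as in Christodoulou's work on the scalar field \cite{C93}.

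\section{The virial identity}

\subsection{The equations in Bondi coordinates}\label{sec:eqs}
Latin indices, traces and $\nabla$ refer to the metric of the $(u,r)$ plane, whose area form is $G\,du\,dr$. Set
\[
 t=r^2,\qquad w=r-2m=rx,\qquad \widehat T_{ab}=T_{ab}-g_{ab}\tr T .
\]
In spherical symmetry \eqref{EE} reads, see \cite{C95},
\begin{gather}
 \nabla_a\nabla_br=\frac{m}{r^2}g_{ab}-r\widehat T_{ab},\qquad \nabla_am=r^2\,\widehat T_{ab}\nabla^br,\label{hess}\\
 \nabla_b(r^2T^{ab})=2rp\,\nabla^ar .\label{cons}
\end{gather}
For a weak solution we require \eqref{hess} almost everywhere and \eqref{cons} in the sense of distributions in $r>0$.

Let $e=T^{00}$, $j=T^{01}$ and $P=T^{11}$ be the components in the orthonormal frame $\pa_u/(G\sqrt x)$, $\nabla r/\sqrt x$. We assume that they are locally bounded up to $r=0$. They satisfy
\[
 e-P=\rho-p\ge0,\qquad P\ge p,\qquad 2|j|\le e+P,\qquad T^{ab}\widehat T_{bc}=\rho p\,\delta^a_c .
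\]
Let $L=\pa_u-\frac12Gx\,\pa_r$ be the ingoing null vector. From \eqref{hess} we get
\begin{equation}\label{radial}
 \pa_rm=t(e-j)\ge t|P-j|,\qquad \pa_r\log G=\frac tw(e+P-2j)\ge0,\qquad Lm=-\tfrac12Gx\,t(e+j)\le0 .
\end{equation}
Thus $G\le1$, and almost everywhere outside $\D$ we have $T=0$ and $G=1$. If \eqref{liquid} holds in $\D$, then $\pa_rm\ge r^2/2$ there, so $R^3/3\le2M<R$ and $R<\sqrt3$.

\subsection{The divergence of the current}
Let $B,S$ be functions of two variables $(r,m)$ which are $C^1$, except that their derivatives may jump across a line $r=\mathrm{const}$. Subscripts on such functions denote partial derivatives in these two variables. Define
\begin{equation}\label{AD}
 A=\frac{S+2mB}{w},\qquad D=S_m+A,\qquad \ep=-\tfrac12rB_m .
\end{equation}

\begin{lemma}\label{identity}
Every weak solution satisfies $\pa_u(G\cJ^u)+\pa_r(G\cJ^r)=-G\,\cH[B,S]$ in $r>0$, where
\begin{gather}
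 \cH[B,S]=S_r+tD(\rho-p)+t(D+A-6B-2rB_r)P+4tB(P-p)+4t^2\ep\,\rho p,\label{H}\\
 G\cJ^u=\frac{2r^3B(j-P)+S}{x}=r(A+B)-r^2B\,\pa_r\log(G^2w),\qquad \cJ^r=2r^3BP-S.\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
The product rule applies because $m$ and $\nabla r$ are locally Lipschitz. For $f=2r^2B/w$, equations \eqref{hess} and \eqref{cons} give
\begin{align*}
 \nabla_a(fr^2T^{ab}\nabla_br)&=f\big(2wp-m(\rho-p)-2r^3\rho p\big)+rw\big(f_rP+r^2f_m\,\rho p\big)\\
 &=2(r^3B)_rP-4tB(P-p)-\frac{2mB}{w}\,t(e+P)+2r^5B_m\,\rho p .
\end{align*}
Also $\nabla_a\nabla^ar=2m/r^2-r(e-P)$ and $\nabla^ar\nabla_ax=x(2m/r^2-2re)$, so
\[
 \nabla_a\big(x^{-1}S\,\nabla^ar\big)=S_r+teS_m+\frac Sw\,t(e+P).
\]
Subtracting and using $e=P+\rho-p$ gives \eqref{H}. The first formula for $G\cJ^u$ and the formula for $\cJ^r$ follow by expanding in the orthonormal frame. The second formula for $G\cJ^u$ follows since $w\,\pa_r\log(G^2w)=1+2t(P-j)$ by \eqref{radial}.
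\end{proof}

The expression $\cH$ is linear in $(B,S)$. For a function $f(r,m)$ we have
\begin{equation}\label{product}
\begin{gathered}
 \cH[fB,fS]=f\,\cH[B,S]+f_r\,(S-2r^3BP)+f_m\,(teS-2r^5B\rho p),\\
 \cH[0,\sqrt w]=\frac{1+2tP}{2\sqrt w}.
\end{gathered}
\end{equation}

\subsection{A criterion for positivity}
Given a reference pressure $p_*(r)$, let $z=t(1+2p_*)$ and
\begin{equation}\label{KH}
 K=D+A-6B-2rB_r+4\ep z,\qquad H=S_r+tD-4t^2\ep\,p_*^2 .
\end{equation}

\begin{lemma}\label{criterion}
At a point where $\ep\ge0$, $D\ge0$ and $K+4(B-\ep z)\ge0$, every state satisfying \eqref{matter} obeys
\begin{equation}\label{lower}
 \cH[B,S]\ge H+tKp+4t^2\ep\,(p-p_*)^2-tD\,\soft .
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{H} write $P=p+(P-p)$. The coefficient of $P-p\ge0$ is $t(K+4B-4\ep z)\ge0$. Now use $\rho-p\ge1-\soft$ and $\rho p\ge p+p^2$.
\end{proof}

Since $S=wA-2mB$, we also have
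\begin{equation}\label{derivs}
 S_r=A+wA_r-(1-x)rB_r,\qquad D=wA_m-A-2B+2\ep(1-x).
\end{equation}
In a region where $D\equiv0$ we have $S_{rm}=-A_r$, and hence
\begin{equation}\label{dust}
 wS_{rm}+S_r=A-(1-x)rB_r .
\end{equation}

\section{Construction of the multiplier}\label{sec:mult}

\subsection{The critical star}
A hard star is a solution, regular at $r=0$, of the Tolman--Oppenheimer--Volkoff equations
\[
 m_*'=r^2(1+p_*),\qquad p_*'=-\frac{(1+2p_*)(m_*+r^3p_*)}{r(r-2m_*)},
\]
on the interval $[0,R]$ which ends at the first zero of $p_*$. A dot will denote $r\,d/dr$. In terms of
\[
 k=1-t,\qquad X=1-\frac{2m_*}{r},\qquad z=t(1+2p_*),\qquad q=k+z=1+2tp_*,\qquad \omega=\frac qX-1\ge0,
\]
the equations become
\begin{equation}\label{tov}
 \dot X=k-z-X=\omega X-2z,\qquad \dot z=(2-\omega)z,\qquad X\dot\omega=(4+\omega)z-2t-\omega q .
\end{equation}
Let $(\beta,a)$ be a solution, regular at $r=0$ with $a(0)=4\beta(0)>0$, of
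\begin{equation}\label{mode}
 \dot\beta=a-4\beta,\qquad X\dot a=ka-\big(2+k(2+\omega)\big)\beta,\qquad\text{and set}\quad \Delta=2a-(2+\omega)\beta .
\end{equation}
This is Chandrasekhar's pulsation equation \cite{Ch} at zero frequency. The displacement is $r\beta$, and $\Delta$ is proportional to the Lagrangian change of the pressure. From \eqref{tov} and \eqref{mode},
\begin{equation}\label{Delta}
 \dot\Delta=\frac{\dot X}{2X}\Delta-\Big(\frac{\omega^2}2+2\omega+\frac2X-2\Big)\beta .
\end{equation}
The following is proved in Appendix~\ref{app:star}.

\begin{prop}\label{star}
There is a hard star, of radius $R_*$ and mass $M_*$, for which $\Delta(R_*)=0$ and
\[
 \Delta\ge0,\qquad 0<a\le4\beta,\qquad \dot X\le0,\qquad t\le z\le\tfrac45\qquad\text{on }[0,R_*].
\]
It satisfies $X_*:=X(R_*)>\frac14$, $R_*^2>\frac35$ and $4M_*^2>\frac29$. Every $M\in(0,M_*]$ is the mass of a hard star.
\end{prop}

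From now on $M_*$ denotes the mass of this star. Once \eqref{mainest} is proved for this value, no hard star can be heavier, so the two definitions of $M_*$ agree. We normalize $\beta(R_*)=1$. Since $(2+\omega)\beta\le2a\le8\beta$, the function $\beta$ is nonincreasing and
\begin{equation}\label{beta}
 1\le\beta\le(R_*/r)^3,\qquad \omega\le6 .
\end{equation}

\begin{prop}\label{mult}
Let $R_0>R_*$. There are $\delta_0>0$ and functions $B>0$ and $S$ on
\[
 \{0<r\le R_0,\ \ 0\le m\le M_*+\delta_0,\ \ 2m<r\},
\]
continuous up to $2m=r$ and $C^1$ on each side of $r=R_*$, such that
\begin{itemize}
\item[(i)] $\cH[B,S]\ge-Ct\,\soft$ for every state satisfying \eqref{matter};
\item[(ii)] $S<0$ for $M_*<m\le M_*+\delta_0$ and $2m\le r\le R_0$;
\item[(iii)] $B$ is Lipschitz, $B_m\le0$, $|S|\le Cr$ and $A\ge-C$.
\end{itemize}
\end{prop}

The proof occupies the rest of this section. For $r\ge R_*$ we set $m_*=M_*$ and $p_*=0$, and we use this $p_*$ in \eqref{KH}. Let
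\[
 w_*=r-2m_*,\qquad \eta=w-w_*=2(m_*-m),\qquad y=\frac w{w_*},\qquad \ell=R_*-2M_*,\qquad \ep_0=\frac1{6\ell}.
\]

\subsection{The multiplier for $r\le R_*$}\label{sec:inside}
We define
\[
 B=\beta+\ep_0\eta,\qquad\text{so that}\qquad \ep=\ep_0r,\qquad \ep_0\eta=\ep(x-X),\qquad rB_r=a-4\beta+\ep(t+z).
\]
We also introduce two functions of $r$,
\[
 b=a-\ep(4X+q),\qquad E=\Delta-2\ep(q-1).
\]

\begin{lemma}\label{coeff}
On $[0,R_*]$ we have $\ep(X+z)<1$, $\dot b\le0<b$ and $E\ge0$.
\end{lemma}

\begin{proof}
Since $w_*'=1-t-z\ge-\frac35$, we have
\begin{equation}\label{wstar}
 w_*\le\ell+\tfrac35(R_*-r).
\end{equation}
As $R_*<4\ell$, this gives $\ep(X+z)=\ep_0(w_*+rz)\le\ep_0(\ell+\frac45R_*)<\frac7{10}$.

Next, \eqref{tov} and \eqref{mode} give
\begin{equation}\label{bdot}
 -X\dot b=\beta(2t+k\omega)+k(4\beta-a)-\ep\big(zq+(2-7k)X\big).
\end{equation}
This is nonnegative, because $\beta\ge\ep(X+z)$ and
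\[
 (2t+k\omega)(X+z)-zq-(2-7k)X=4kX+k\omega z+(k-z)^2+2z(1-z)\ge0 .
\]
Moreover $a(R_*)=(1+X_*)/(2X_*)$, so $b(R_*)=(2-X_*)/(6X_*)>0$.

Finally $E(R_*)=0$, and by \eqref{Delta} we have $\dot E=\dot\Delta-6\ep(q-1)+2\ep\omega z\le-2\omega(\beta-\ep z)\le0$.
\end{proof}

In particular $B\ge\beta-\ep X>\ep z$. By Lemma~\ref{criterion}, for (i) it suffices to arrange $0\le D\le C$, $K\ge0$ and $H\ge0$. With our choice of $B$,
\begin{equation}\label{A0}
 K=D+A-A_0,\qquad A_0=\omega\beta+E+6\ep_0\eta,\qquad A_0+2B-2\ep(1-x)=2b+10\ep x .
\end{equation}

\subsubsection{The hard region}
Let
\[
 \widehat D=E+b\log y+11\ep_0\eta .
\]
By Lemma~\ref{coeff} this is strictly increasing in $w$ and has a unique zero $w_1(r)\le w_*(r)$, which is smooth in $r>0$. Note that $w_1(R_*)=\ell$. For $w\ge w_1$ we define $S$ through
\begin{equation}\label{Ahard}
 A=\omega\beta-b\log y-5\ep_0\eta .
\end{equation}
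Then $wA_m=2b+10\ep x$, so \eqref{derivs} and \eqref{A0} give $K=0$ and $D=\widehat D$. As $y\le4$, we have $0\le D\le C$, and $A=A_0-D$ is bounded.

We compute $H$ from \eqref{KH} and \eqref{derivs}, using $\eta_r=t+z$. The terms containing $\log y$ add up to $-(X\dot b\,y+kb)\log y$. The other terms form the affine function of $x$
\begin{multline*}
 \omega\beta-b+tE-\ep(q-1)^2+(11t-5)\ep(x-X)-(1-x)\big(a-4\beta+\ep(t+z)\big)\\
 +x\Big(\dot\omega\beta+\omega\dot\beta+\frac{b(k-z)}X-5\ep(t+z)\Big).
\end{multline*}
By \eqref{tov}, \eqref{mode} and \eqref{bdot}, it vanishes at $x=X$ and equals $-X\dot b-kb$ at $x=0$. Therefore
\begin{equation}\label{Hhard}
 H=-X\dot b\,(y\log y-y+1)+kb\,(y-1-\log y)\ge0 .
\end{equation}

\subsubsection{The dust region}
For $0<w<w_1$ we continue $S$ by solving the linear equation $D=0$ in $m$. Since $\widehat D=0$ at $w=w_1$, the resulting function is $C^1$. By \eqref{derivs} and \eqref{A0},
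\[
 (\sqrt w\,K)_m=\frac{2b+22\ep x}{\sqrt w},\qquad\text{and so}\qquad 0\le K\le C/\sqrt x .
\]
As $A=A_0+K$, this proves (iii) for $r\le R_*$. It also shows that $S$ extends continuously to $w=0$, with the value $-rB<0$.

By \eqref{dust} we have
\[
 w^{3/2}\big(H/\sqrt w\big)_m=K+\Theta,\qquad \Theta=A_0-(1-x)rB_r-\ep(q-1)^2 .
\]
The function $\Theta$ is affine in $x$, and
\begin{align*}
 \Theta|_{x=0}&=b+2\big(\beta-\ep(X+z)\big)+\ep q(2-q),\\
 \Theta|_{x=1}&=E+6\ep(1-X)+\omega\beta-\ep(q-1)^2 .
\end{align*}
Both are nonnegative, since $1\le q<2$ and $\omega\beta\ge\ep\omega X\ge\ep(q-1)$. Hence $H\ge0$ in the dust region also. This proves (i) for $r\le R_*$.

\subsection{The sign of $S$ at the critical mass}

\begin{lemma}\label{line}
We have $S_r(r,M_*)>0$ for $2M_*<r<R_*$.
\end{lemma}

\begin{proof}
Recall that $S_r=H-tD+\ep(q-1)^2$. This is positive in the dust region. In the hard region it suffices to prove $t\widehat D\le H$. Below all functions are restricted to $m=M_*$, where $y\le1$, and a prime denotes $d/dr$. By \eqref{bdot},
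\[
 \Gamma:=kb-X\dot b=\beta\Big(2+k+\frac{kq}X\Big)-\ep\big(q^2+(2-3k)X\big).
\]
From \eqref{Hhard} we have $H\ge\frac12\Gamma(1-y)^2$ in the hard region. Differentiating $\widehat D$ gives
\begin{equation}\label{Dprime}
 w_*\widehat D'=\Psi+X\dot b\log y+b\,(y^{-1}-1)\ge\Psi+\Gamma(1-y),
\end{equation}
where, by \eqref{Delta},
\begin{align*}
 \Psi&=X\dot E+(t+z)(b+11\ep X)\\
 &=a(1-X)-\beta\big(2-4X+k(2+\omega)\big)+12t\ep X+\ep(q-1)(q-X).
\end{align*}

We first bound $\Gamma$. Since $R_*-r<\ell$, \eqref{wstar} gives $\ep X\le\frac4{15}\le\frac4{15}\beta$. Using $q\le k+\frac45$ we get
\[
 \frac\Gamma\beta\ge2+k+\frac qX\cdot\frac{55k-16}{75}-\frac4{15}\max(2-3k,0).
\]
Here $k\ge\frac15$ and $1\le q/X\le7$. It follows that $\Gamma\ge\beta$ everywhere, and $\Gamma\ge\frac94\beta$ where $t\le\frac35$.

Next we bound $\Psi$. Let $s=r/R_*$. We have $12\ep X\ge2s\ge2s^4\beta$, by $X\ge X_*$ and \eqref{beta}. Using $2a\ge(2+\omega)\beta$, $\omega\le6$ and $X\ge\frac14$, we find
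\[
 \frac\Psi\beta\ge(2+\omega)\Big(\frac{1-X}2-k\Big)-2+4X+2ts^4\ge-\max(6-8t,1)+2ts^4 .
\]
If $t\ge\frac35$, this is at least $-\frac65(1-s^4)\ge-\frac85(1-s^3)$. If $t\le\frac35$, then since $t\ge\frac35s^2$ it is at least $-6+\frac65(4s^2+s^6)\ge-6(1-s^3)$, by the inequality of arithmetic and geometric means.

Now $w_*-w=\int_r^{R_*}(t+z)\,dr\ge\frac23(R_*^3-r^3)$. Also $w\le\frac23r^3$, because $r-\frac23r^3\le\sqrt2/3<2M_*$. Hence $y\le s^3$, and we may replace $1-s^3$ by $1-y$ in the bounds for $\Psi$.

Fix $r$. Put $(c_0,c_1)=(1,\frac35)$ if $r^2\ge\frac35$, and $(c_0,c_1)=(\frac94,\frac{15}4)$ otherwise. We have shown that $\Gamma(r)\ge c_0\beta(r)$. By \eqref{Dprime} and the monotonicity of $\beta$, on all of $[r,R_*]$ we have
\[
 w_*\widehat D'\ge-c_1\beta(r)(1-y),\qquad w_*y'=1-y+y(t+z)\ge\min(1,2r^2).
\]
At $R_*$ we have $\widehat D=0$ and $y=1$. Integrating, we obtain at the point $r$
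\[
 t\widehat D\le\frac{c_1t}{\min(1,2t)}\,\beta\,\frac{(1-y)^2}2\le c_0\beta\,\frac{(1-y)^2}2\le H. \qedhere
\]
\end{proof}

At $(R_*,M_*)$ we have $S=0$ and $S_m=-A=-2M_*/\ell<0$. By Lemma~\ref{line}, $S(r,M_*)<0$ for $2M_*\le r<R_*$. Property (ii) for $r\le R_*$ and small $\delta_0$ follows, from $S_m<0$ near $r=R_*$ and from continuity elsewhere.

\subsection{The multiplier for $r\ge R_*$}
Let a superscript $0$ denote the value at $r=R_*$ of a function from Section~\ref{sec:inside}, regarded as a function of $\eta=2(M_*-m)$. Set
\[
 \omega_*=\frac{2M_*}{\ell}<3,\qquad \kappa=4+\frac{M_*-R_*^3/3}{\ell}\ge4,\qquad \tau=\Big(\frac{R_*}r\Big)^{\kappa},\qquad \varsigma=\frac{\ell}{w_*}\le1 .
\]
We define
\[
 B=\frac\tau\varsigma\,(1+\ep_0\eta),\qquad\text{so that}\quad \ep=\frac\tau\varsigma\,\ep_0r,\qquad\text{and}\qquad S=\tau S^0\quad\text{for }m\le M_* .
\]

\subsubsection{The region $m\le M_*$}
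Here $0\le\eta\le2M_*$. With $b=b(R_*)$ and $y^0=1+\eta/\ell$ we have $S^0(0)=0$ and
\[
 D^0=b\log y^0+11\ep_0\eta,\qquad D^0+A^0=\omega_*+6\ep_0\eta,\qquad \frac{dS^0}{d\eta}=\frac{M_*}\ell-b\log y^0-8\ep_0\eta .
\]
It follows that $S^0\le(M_*-\frac23\eta)\eta/\ell\le2mB^0\eta/\ell$, which says that $A^0\le2mB^0/\ell$. Since
\[
 \frac A\tau=\frac{w^0A^0+(r-R_*)\,2mB^0/\ell}{w^0+(r-R_*)},
\]
we conclude that $A\ge\tau A^0$ and $D\ge\tau D^0\ge0$.

Next, $rB_r=(1+\omega_*\varsigma-\kappa)B$ and $2(\kappa-4)=\omega_*-4\ep_0R_*^3$. Therefore
\[
 \frac\varsigma\tau K\ge\omega_*(1-\varsigma)+4\ep_0(r^3-R_*^3)+\ep_0\eta\big((6-2\omega_*)\varsigma+2(\kappa-4)\big)\ge4\ep_0(r^3-R_*^3).
\]
Thus $K\ge0$. Also $K+4(B-\ep z)>0$, because $z=t$ and $\ep_0R_*^3<1$.

Finally $H\ge(\tau/r)\Phi(\eta)$, where $\Phi=R_*^3D^0-\kappa S^0$. We have $\Phi(0)=0$, and since $\kappa\ell>R_*>R_*^3$,
\[
 \Phi''=b\,\frac{\kappa w^0-R_*^3}{(w^0)^2}+8\kappa\ep_0>0 .
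\]
Moreover, since $R_*^2>\frac35$ and $X_*>\frac14$,
\[
 4X_*^2\,\Phi'(0)=2R_*^2(1+3X_*)-(1-X_*)(1+7X_*)>(7X_*-1)\big(X_*-\tfrac15\big)>0 .
\]
Hence $H\ge0$, and (i) follows from Lemma~\ref{criterion}.

\subsubsection{The region $M_*\le m\le M_*+\delta_0$}
On $m=M_*$ we have $S=D=H=0$ and $A=2M_*B/w_*>0$. We continue $S$ to $m>M_*$ by solving $D=0$. The result is $C^1$, and at $r=R_*$ it agrees with the function already defined. Since $S_m=-A$, property (ii) holds for small $\delta_0$.

By \eqref{dust}, $w_*H_m=2\kappa M_*B/r>0$ on $m=M_*$. So for $R_*\le r\le R_0$ and small $\delta_0$ we have
\[
 H\ge c(m-M_*),\qquad K\ge-C(m-M_*),\qquad \ep\ge c,\qquad K+4(B-\ep z)>0,
\]
with $c>0$. The right side of \eqref{lower} is then at least $c(m-M_*)-C(m-M_*)^2\ge0$. Property (iii) is clear for $r\ge R_*$, since $w$ is bounded below there. This completes the proof of Proposition~\ref{mult}.

\section{A priori bounds for a body above the critical mass}

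In this section we prove Theorem~\ref{main}. We may assume that $\Sigma=1+|\Ds|$ is finite. Constants depend only on $M$, $R_0$ and $\inf_rx(0,r)$.

We will apply Lemma~\ref{identity} to bounded pairs $(B,S)$ which vanish for $m$ near $M$ and are multiples of $(0,\sqrt w)$ near $r=0$. For such a pair there is no flux at the center. Hence $V(u)=\int_0^\infty G\cJ^u\,dr$ agrees almost everywhere with an absolutely continuous function, and
\begin{equation}\label{V}
 V'(u)=-\int_0^\infty G\,\cH\,dr,\qquad V(0)\le C .
\end{equation}
The last bound holds because $|G\cJ^u|\le C(1+\pa_rm)/x$, by \eqref{radial} and \eqref{flux}.

\subsection{The redshift estimate}

\begin{prop}\label{redshift}
There is $r_0\in(0,M_*)$ such that $\int_0^{u_+}G(u,r_0)\,du\le C\Sigma$.
\end{prop}

\begin{proof}
Take $(B,S)$ from Proposition~\ref{mult}, increasing $R_0$ if necessary. Fix $M_*<M_1<M_2<\min(M,M_*+\delta_0)$. Let $\varphi(m)$ be smooth and nonincreasing, equal to $1$ for $m\le M_1$ and to $0$ for $m\ge M_2$. By (ii) there is $\delta>0$ such that $S+\delta\sqrt w\le-\delta$ for $M_1\le m\le M_2$. Let $\zeta(r)$ increase smoothly from $0$ to $1$ on $[r_0,2r_0]$, with $\zeta'\le2/r_0$. We use the pair
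\[
 \widetilde B=\varphi\zeta B,\qquad \widetilde S=\varphi\,(\zeta S+\delta\sqrt w).
\]

By (iii), $\zeta'(S-2r^3BP)\ge-C(1+tP)$ with $C$ independent of $r_0$. On the support of $\zeta'$ we have $w\le2r_0$, so for small $r_0$ this term is absorbed by $\delta\,\cH[0,\sqrt w]$. Fix such an $r_0$. From \eqref{product}, (i) and $\pa_rm\le2te$ we get
\[
 \cH[\widetilde B,\widetilde S]\ge\tfrac\delta2|\varphi'(m)|\,\pa_rm-Ct\,\mathbf 1_{\Ds}.
\]
On each cone $|\varphi'(m)|\,\pa_rm\,dr$ is a probability measure supported in $r>r_0$. Let $\overline G(u)$ be the mean of $G$ with respect to it, and let $I(u)=\int_0^u\overline G\,du'$. Then \eqref{V} gives
\begin{equation}\label{Vupper}
 V(u)\le C\Sigma-\tfrac\delta2I(u).
\end{equation}

We bound $V$ from below using the second formula in \eqref{flux}, which has three parts. By (iii), the part $r(\widetilde A+\widetilde B)$ is at least $r\varphi\,(\delta/\sqrt w-C)$. Along the cone we have $\pa_r(r^2\widetilde B)\le Cr\varphi$, because $\widetilde B_m\le0\le\pa_rm$. Hence
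\[
 -\int r^2\widetilde B\,\pa_r\log w\,dr=\int\pa_r(r^2\widetilde B)\log\frac w{R_0}\,dr\ge-C\int r\varphi\log\frac{R_0}w\,dr .
\]
Since $\delta/\sqrt w$ dominates the logarithm, these two parts together contribute at least $-C$. For the third, we integrate by parts and use Jensen's inequality:
\[
 \int r^2\widetilde B\,\pa_r\log G\,dr\le C\int_{r_0}^\infty\varphi\,\pa_r\log G\,dr
 =C\int|\varphi'|\,\pa_rm\,\log\frac{G}{G(u,r_0)}\,dr\le C\log\frac{\overline G(u)}{G(u,r_0)} .
\]
Comparing with \eqref{Vupper}, and recalling that $G(u,r_0)\le\overline G(u)$, we find
\[
 G(u,r_0)\le I'(u)\,\min\big(1,\exp(C\Sigma-cI(u))\big)
\]
for almost every $u$, with $c>0$. The result follows by integration.
\end{proof}

\begin{remark}
This proof uses only the part $m\le M_2$ of the body, and $M_2$ may be arbitrarily close to $M_*$. So a core of mass greater than $M_*$ cannot remain liquid for an infinite central proper time in the region \eqref{bondi}, whatever matter surrounds it.
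\end{remark}

\subsection{The estimate up to the surface}
Away from the center we can use a much simpler multiplier. With $\gamma=r_0/16$ let
\[
 B=\frac w{2r^4},\qquad S=-\frac{\gamma w}{r^2}.
\]
Then $\ep>0$, $D=m/r^4+\gamma/r^2$ and $D+A-6B-2rB_r=0$. For $r\ge r_0/4$,
\[
 S_r+tD=\gamma+\frac\gamma{r^2}+\frac{m(r-4\gamma)}{r^3}\ge\gamma .
\]
Lemma~\ref{criterion} with $p_*=0$ gives $\cH[B,S]\ge\gamma-Ct\,\soft$ there.

Let $\zeta_1(r)$ increase from $0$ to $1$ on $[r_0/4,r_0/2]$, and let $\zeta_2(r)$ decrease from $1$ to $0$ on $[r_0/2,r_0]$. Let $\varphi(m)$ now decrease from $1$ to $0$ within $(M_*,M)$. For a large constant $N$, \eqref{product} shows that
\[
 \cH\big[\varphi\zeta_1B,\ \varphi(\zeta_1S+N\zeta_2\sqrt w)\big]\ge\gamma\varphi+c\,x\,|\varphi'|\,\pa_rm-C\,\mathbf 1_{\{r\le r_0\}}-Ct\,\mathbf 1_{\Ds},
\]
with constants independent of $\varphi$. For this pair $V\ge-C$, by the first formula in \eqref{flux}, because $B/x$ and $S/x$ are bounded for $r\ge r_0/4$. Since $G$ is nondecreasing in $r$, \eqref{V} and Proposition~\ref{redshift} give
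\[
 \int_0^{u_+}\!\!\int_0^\infty G\big(\varphi+x\,|\varphi'|\,\pa_rm\big)\,dr\,du\le C\Sigma .
\]
Let $\varphi$ tend to $\mathbf 1_{\{m<M\}}$. Then $|\varphi'|\,\pa_rm\,dr$ tends to the unit mass at $r=R(u)$, where $G=1$. Fatou's lemma bounds the second and third terms of \eqref{mainest}. The first is bounded by Proposition~\ref{redshift}.

Since $Lm\le0$, ingoing null rays which start in $\D$ stay in $\D$. They satisfy $dr/du\ge-\frac12$, so $R(u')\ge R(u)-\frac12(u'-u)$ for $u'>u$. If $u_+=\infty$, this and the integrability of $1-2M/R$ imply $R\to2M$. The last statement of Theorem~\ref{main} follows from Proposition~\ref{star}. \qed

\section{Global existence for the hard phase}\label{sec:hard}

\subsection{The free boundary problem}
A spherically symmetric flow in the hard phase has a potential $\phi$, with
\[
 \Box_g\phi=0,\qquad \sigma=-g(\nabla\phi,\nabla\phi),\qquad U=-\frac{\nabla\phi}{\sqrt\sigma},\qquad p=\rho-1=\frac{\sigma-1}2,
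\]
see \cite{C95}. Following \cite{C86}, we set
\[
 F=Gx,\qquad \psi=\pa_r\phi,\qquad \theta=r\psi,\qquad h=\pa_r(r\phi)=\phi+\theta,\qquad f=\pa_rh .
\]
Then $\psi=r^{-2}\int_0^rrf\,dr$. In this section and in Appendix~\ref{app:local}, subscripts denote coordinate derivatives. The equations in $\D$ are
\begin{equation}\label{hardeq}
 (\log G)_r=r\psi^2,\qquad (rF)_r=(1-r^2)G,\qquad Lh=\tfrac12F_r\theta,
\end{equation}
and the boundary conditions are
\begin{equation}\label{bc}
 G=1,\qquad \sigma=1,\qquad R'+\frac F2=\frac{L\phi}\psi\qquad\text{at }r=R(u).
\end{equation}
The last one says that the surface moves with the fluid. Differentiating or integrating \eqref{hardeq} in $r$, one finds
\begin{gather}
 2m_r=r^2+x\theta^2,\qquad F_r=G\Big(\frac{2m}{r^2}-r\Big),\qquad Lm=-\frac{r^2F}4-\frac{r^2(L\phi)^2}G,\label{mass}\\
 \Xi:=2rL\phi=\int_0^rF\psi\,dr,\qquad \sigma=\frac{\psi\,\Xi}{rG},\qquad L\theta=\tfrac12F_r\theta-L\phi,\label{theta}\\
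 Lf=F_r\big(f-\tfrac32\psi\big)+G\theta\big(\tfrac12(1-r^2)\psi^2-1\big),\label{feq}\\
 Ln=-r^2L\phi,\qquad\text{where}\quad n=\int_0^rr^2\psi\,dr .\label{number}
\end{gather}
At the surface $R'+F/2=1/(2\psi^2)$. It follows that the mass $M=m(u,R)$ and the particle number $N=n(u,R)$ are constant. Note that $rF$ increases for $r<1$ and decreases for $r>1$. Hence $x>0$ on a cone as soon as $R>2M$, and then $R<\sqrt3$ by \eqref{mass}.

\emph{Initial data} consist of $R(0)>0$ and a Lipschitz function $h(0,\cdot)$ on $[0,R(0)]$, such that $\psi>0$ for $r>0$, $\sigma=1$ at $r=R(0)$, and $R(0)>2M$. A \emph{solution} has $R\in C^1$, $R>2M$, and $h$ Lipschitz on $\D\cap\{u\le u_1\}$ for every $u_1<u_+$. Smooth solutions belong to this class. As long as $p\ge0$, a solution extended by the Schwarzschild metric is a body in the sense of Theorem~\ref{main}, with $\Ds$ empty. Data with $M>M_*$ are obtained, for instance, by adding a thin layer with $\sigma=1$ to the critical star.

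We will use that derivatives in $u$ are controlled by $\psi$ alone. From \eqref{theta},
\begin{equation}\label{energy}
 (\theta^2)_u-\big(\tfrac12F\theta^2\big)_r=\tfrac12F_r\theta^2-2\theta L\phi .
\end{equation}

\begin{lemma}\label{lip}
Suppose that \eqref{hardeq} holds with $h$ Lipschitz, $r\le2$ and $|\psi|\le C_0$, and parametrize the cones so that $G=1$ at $r=0$. Then $G$, $F$ and $\Xi$ are Lipschitz, with constants depending only on $C_0$.
\end{lemma}

\begin{proof}
The functions $\log G$, $F$, $F_r$, $L\phi$ and $\phi_u$ are bounded. Divide \eqref{energy} by $r$ and integrate by parts over $[0,r]$. This bounds $(\log G)_u$, and hence $F_u$. Finally,
\[
 \Xi_u=\int_0^r(F_u\psi-F_r\phi_u)\,dr+\big[F\phi_u\big]_0^r . \qedhere
\]
\end{proof}

The next lemma is proved in Appendix~\ref{app:local}.

\begin{lemma}\label{local}
Every set of initial data has a unique maximal solution. Its time of existence is bounded below in terms of $M$ and upper bounds for $\|f(0,\cdot)\|_{L^\infty}$ and $1/(R(0)-2M)$.
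\end{lemma}

The first part of Theorem~\ref{hard} follows from a stronger statement, which allows negative pressure.

\begin{prop}\label{censor}
If $\sigma>0$ for $r>0$ throughout the maximal solution, then $u_+=\infty$.
\end{prop}

To prove it, suppose that $u_+<\infty$. By \eqref{theta} we have $\psi>0$ and $L\phi>0$, so $\phi$ increases in both $r$ and $u$. Also $F\le G\le1$ and $-2\le F_r\le1/r$.

\subsection{The estimates away from the center}
Since $R'\ge-\frac12(1-2M/R)$, we have $R-2M\ge c>0$. Along the surface $\phi$ is proper time, so $(d\phi/du)^2=1-2M/R+2R'$. The right side has bounded integral, because $R<\sqrt3$. Hence $\phi$ is bounded on the surface, and by monotonicity it is bounded in $\D$.

Fix a small $r_1>0$. Integrating \eqref{energy} and using \eqref{bc} gives
\[
 \frac d{du}\int_{r_1}^R\theta^2\,dr\le\frac{R^2}2+\frac1{2r_1}\int_{r_1}^R\theta^2\,dr .
\]
So $G$ is bounded below on $r\ge r_1$. By \eqref{hardeq} and the monotonicity properties of $rF$, the function $F$ is then bounded below on $r\ge2r_1$. Since $\phi$ is bounded, $n(u,2r_1)\le Cr_1^2\le N/2$ if $r_1$ is small. Therefore $\Xi(u,R)\ge c$, and $\theta(u,R)=R^2/\Xi$ is bounded. Integrating $L\theta\le\theta/(2r)$ from the surface or from the initial cone, we conclude that
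\begin{equation}\label{away}
 \psi\ \text{is bounded on }\D\cap\{r\ge r_1\},\quad\text{for every }r_1>0 .
\end{equation}

\subsection{The estimates at the center}
Let $\delta\le\frac14$ be a small absolute constant, to be fixed in the next lemma. Choose $u_0<u_+$ such that $u_+-u_0<\min(\delta,M)$ and such that $\phi(\cdot,0)$ increases by at most $\delta/4$ on $[u_0,u_+)$.

\begin{lemma}\label{small}
There is $\Lambda_0$ with the following property. Let $r=\gamma(u)$ be an ingoing null ray with $\gamma(u_0)\le\delta$, and let $u_2<u_+$. If $\theta\le\delta$ in $\{u_0\le u\le u_2,\ r\le\gamma(u)\}$, then $|f|\le\Lambda_0$ there.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the larger of $1$ and the essential supremum of $|f|$ in this region. Set $\vartheta(r)=\min(\delta,\Lambda r)$. Then $\theta\le\vartheta$ and $r\le\vartheta$. By \eqref{mass}, $x\ge1-2\vartheta^2\ge\frac12$ and $|F_r|\le2G\vartheta^2/r$. Parametrizing the ingoing rays by $r$, we get from \eqref{feq}
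\[
 \Big|\frac{df}{dr}\Big|\le\frac{8\vartheta^2}r|f|+\frac{18\vartheta^3}{r^2},\qquad\text{while}\qquad
 \exp\int_0^r\frac{8\vartheta^2}{r}\,dr\le C\Big(1+\frac{\Lambda r}\delta\Big)^{1/2}.
\]
Gronwall's inequality gives $\Lambda\le1+C\Lambda^{1/2}\|f(u_0,\cdot)\|_{L^\infty}+C\delta^2\Lambda$, with an absolute constant $C$. We fix $\delta$ so that $C\delta^2\le\frac12$.
\end{proof}

Consider the ingoing rays from $u=u_0$ which reach the center before $u_+$. They fill a region $r<\gamma_0(u)$, where $\gamma_0$ is an ingoing ray with $\gamma_0(u)\le\frac12(u_+-u)$. Along each of them $\theta$ vanishes at the final point $(u',0)$. Integrating the last equation in \eqref{theta} backwards from that point, and using $F_r\ge-2$ and $L\phi>0$, we get the key bound
\[
 \theta(u,r)\le\exp(u_+-u_0)\,\big(\phi(u',0)-\phi(u,r)\big)\le\frac\delta2\qquad\text{for }r\le\gamma_0(u).
\]

Choose $u_1\in(u_0,u_+)$ with $\gamma_0(u_1)<\delta/\Lambda_0$. By continuity there is a ray $\gamma>\gamma_0$ with $\gamma(u_0)\le\delta$ and $\gamma(u_1)<\delta/\Lambda_0$, such that $\theta<\delta$ for $u_0\le u\le u_1$ and $r\le\gamma(u)$. For $u\ge u_1$ and $r\le\gamma(u)$, the bound $|f|\le\Lambda_0$ implies $\theta\le\Lambda_0r/2\le\delta/2$. So Lemma~\ref{small} and a continuity argument give $|f|\le\Lambda_0$ for $r\le\gamma(u)$ and all $u\in[u_0,u_+)$.

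In this region $F_r$ is bounded, so $\gamma-\gamma_0$ is bounded below by a positive constant. Together with \eqref{away}, this shows that $\psi$ is bounded in $\D$.

\subsection{The end of the proof}
Now $G$ is bounded below, so $u$ is comparable to proper time at the center. At the surface $1/\psi=\Xi/R$ is bounded, and so is $R'$. By Lemma~\ref{lip}, $\theta(u,R(u))=R^2G/\Xi$ is uniformly Lipschitz in $u$. Its derivative is $L\theta+(f-\psi)/(2\psi^2)$, so $f$ is bounded on the surface. Equation \eqref{feq} is linear in $f$ with bounded coefficients, so $f$ is bounded in $\D$. Lemma~\ref{local} then extends the solution past $u_+$. This contradiction proves Proposition~\ref{censor}.

Finally let $p\ge0$ and $M>M_*$. By Proposition~\ref{redshift}, the ingoing ray which starts at $r=r_0$ at a sufficiently late time stays in $r\ge r_0/2$ forever. Since $0\le n\le N$, equation \eqref{number} shows that $\phi$ increases by at most $4N/r_0^2$ along this ray. By the definition of $n$, it increases by at most the same amount along each outgoing cone from the ray to the surface. So the proper time of the surface is finite, and $R\to2M$ by Theorem~\ref{main}. This proves Theorem~\ref{hard}. \qed

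\appendix

\section{Basic estimates for hard stars}\label{app:star}

We prove Proposition~\ref{star}. For each central pressure $p_c>0$ there is a unique hard star. It has finite radius $R$ and satisfies $X>0$. The star and the regular solution of \eqref{mode} are smooth in $t=r^2$ and depend continuously on $p_c$, by the standard theory at the singular point $r=0$; see \cite{RS,FS}.

Call a hard star \emph{stable} if $\Delta\ge0$ on $[0,R]$. For a stable star $\dot\beta\ge(\frac\omega2-3)\beta$, so $\beta>0$. By \eqref{Delta}, $\Delta/\sqrt X$ is then strictly decreasing, so $\Delta>0$ for $r<R$. Set
\[
 \mu=1-X-\frac t3>0,\qquad \lambda=\frac z\mu,\qquad \nu=4-\frac a\beta .
\]
Then $\Delta=\beta(6-\omega-2\nu)$ and $\omega X=\mu+z-\frac23t$. From \eqref{tov} and \eqref{mode},
\begin{gather}
 \dot\mu=z-\mu,\qquad \dot\lambda=\lambda(3-\omega-\lambda),\qquad
 \frac{\dot\omega}\omega=2-\omega+\frac{\lambda(1+\omega)-3}{1+\lambda-\frac23\lambda\,t/z},\label{A1}\\
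 \dot\nu=-\nu(4-\nu)+\frac{2t+k(\omega+\nu)}X .\label{A2}
\end{gather}
At the center, up to terms $O(t^2)$,
\begin{equation}\label{A3}
 \omega=\omega_1t,\qquad \lambda=3-\tfrac35\omega_1t,\qquad \nu=\tfrac15(2+\omega_1)t,\qquad\text{where}\quad\omega_1=\tfrac23+\tfrac83p_c .
\end{equation}
Let $r_1$ be the first radius at which $\omega=2$, or $r_1=R$ if there is none. In the next two subsections the star is assumed stable.

\subsection{The estimates for $r\le r_1$}
We claim that
\begin{equation}\label{A4}
 3-\tfrac34\omega\le\lambda\le3-\tfrac12\omega .
\end{equation}
Both inequalities are strict for small $r>0$, by \eqref{A3}. While they hold we have $\lambda\ge\frac32$ and $\lambda(1+\omega)\ge3$. As $0<t\le z$, \eqref{A1} then gives
\[
 \frac35\le\frac{3\lambda-1-\omega}{1+\lambda}\le\frac{\dot\omega}\omega\le2-\omega+\frac{3\lambda(1+\omega)-9}{3+\lambda}.
\]
At a point of equality on the left, respectively on the right, of \eqref{A4} we would have
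\[
 \dot\lambda+\tfrac34\dot\omega\ge\frac\omega4\cdot\frac{21-(6-\lambda)^2}{1+\lambda}>0,\qquad
 \dot\lambda+\tfrac12\dot\omega\le-\frac\omega2\cdot\frac{5(\lambda-2)^2+1}{3+\lambda}<0 .
\]
This proves \eqref{A4}.

The relation $\omega X=\mu+z-\frac23t$ can be written as $\omega=(1+\omega)(\mu+\frac z3)+\frac13(2-\omega)(z-t)$. The last term is nonnegative, and it vanishes at $r_1$. With \eqref{A4} we get
\begin{equation}\label{A5}
 z\le\frac{3\omega(6-\omega)}{(1+\omega)(12-\omega)}\le\frac45\quad\text{on }[0,r_1],\qquad
 z\ge\frac{3\omega(4-\omega)}{(1+\omega)(8-\omega)}\quad\text{at }r_1 .
\end{equation}
The last expression is at least $\frac23$ when $\frac32\le\omega\le2$.

Next we claim that $\nu\le\frac32\omega$ as long as $\omega\le\frac32$. This is strict for small $r>0$. At a point of equality, \eqref{tov} and \eqref{A2} give
\[
 X\big(\tfrac32\dot\omega-\dot\nu\big)=(1+4\omega)z+\Big(\mu+\frac z3\Big)\Big(2-\frac{25}4\omega\Big)+\frac{38-25\omega}6(z-t).
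\]
By \eqref{A4} we have $\mu+\frac z3\le\frac{13}{15}z$. So the right side is at least $z\min(1,\frac{41}{15}-\frac{17}{12}\omega)>0$, which proves the claim. Consequently
\begin{equation}\label{A6}
 \Delta>0\quad\text{at all points of }[0,r_1]\text{ where }\omega<\tfrac32 .
\end{equation}

\subsection{The estimates for $r\ge r_1$}
Suppose that $r_1<R$. While $z>\mu$, define
\[
 \alpha=\omega+\nu-3,\qquad \gamma=\frac{z(\omega-2)}{z-\mu},\qquad Q(\xi)=\frac zX(1+\omega-\xi)+\xi(\xi+3-\omega).
\]
Then $\Delta=\beta(\omega-2\alpha)$. From \eqref{tov}, \eqref{A1} and \eqref{A2},
\begin{equation}\label{A7}
 \dot\alpha=Q(\alpha),\qquad \dot\gamma=Q(\gamma)+\frac{2t}{3X}\gamma,\qquad \dot z-\dot\mu=-(1+\gamma)(z-\mu).
\end{equation}
By \eqref{A3}, $\alpha-\gamma=\frac25t+O(t^2)$. Since $\gamma\le0$ on $[0,r_1]$, comparison in \eqref{A7} gives $\alpha(r_1)>\gamma(r_1)=0$. We claim that
\begin{equation}\label{A8}
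 z>\mu\qquad\text{and}\qquad 0\le\gamma\le\tfrac32\alpha\qquad\text{on }[r_1,R].
\end{equation}

By \eqref{A7}, $z>\mu$ persists while $\gamma$ is bounded. Also $\gamma>0$ for $r>r_1$, because $Q(0)>0$. Suppose that $\gamma=\frac32\alpha$ at some $r<R$. There $\alpha<\omega/2$, so $z-\mu\ge4z(\omega-2)/(3\omega)$. Using $\omega X=2z-\frac23t-(z-\mu)$ we get
\begin{align*}
 X\big(\dot\gamma-\tfrac32\dot\alpha\big)&=-\frac z2(1+\omega)+\frac34X\alpha^2+t\alpha\\
 &<-\frac z2(1+\omega)+\frac{3\omega}{16}\Big(2z-\frac{2t}3-\frac{4z(\omega-2)}{3\omega}\Big)+\frac{t\omega}2=-\frac38\,\omega(z-t)\le0 .
\end{align*}
This proves \eqref{A8}. In particular $\omega\ge2$ and $\dot z\le0$ on $[r_1,R]$.

For every stable star we now have $z\le\frac45$ and $\dot X=-(z-\mu)-\frac23t\le0$ on $[0,R]$. Since $k>0$, \eqref{A2} and \eqref{A3} give $\nu\ge0$. Thus $0<a\le4\beta$ and $\omega\le6$. On $[r_1,R]$ we have $4-\nu\ge1+\frac\omega2\ge2$, and so
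\begin{equation}\label{A9}
 \dot\alpha=\frac zX(4-\nu)+\alpha\nu\ge\frac{2z}X\ge\omega,\qquad 0<\alpha\le\frac\omega2\le3 .
\end{equation}

\subsection{The critical star}
We have $\log(1+2p_c)=\int_0^R\omega\,dr/r$. For a stable star this is at most $\frac{10}3+3$, by $\dot\omega\ge\frac35\omega$ on $[0,r_1]$ and by \eqref{A9}. On the other hand, as $p_c\to0$ the radius and the mass tend to zero, and $\Delta>0$ on $[0,R]$ because $\Delta(0)=6\beta(0)$.

Hence there is a smallest $p_c$ for which $\Delta$ has a zero in $[0,R]$. This star is stable, so the zero is at $r=R$. We call it the critical star. By continuity every smaller mass is attained. It remains to prove the three numerical bounds. In the rest of the proof $t,X,\omega$ without argument denote values at $r=R$, where $z=t$, $\omega=(1-X)/X$ and $4M_*^2=t(1-X)^2$.

If $r_1=R$, then $\frac32\le\omega\le2$ by \eqref{A6}. So $\frac13\le X\le\frac25$, and $t\ge\frac23$ by \eqref{A5}. Hence $4M_*^2\ge\frac6{25}>\frac29$.

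If $r_1<R$, then $X\le\frac13$. At $r=R$, the inequality $\gamma\le\frac32\alpha=\frac34\omega$ reads
\[
 8tX\ge3(1-X)^2 .
\]
Since $t\le\frac45$, this gives $X>\frac14$. It also gives $t>\frac35$ if $X\le\frac3{10}$.

For $X\ge\frac3{10}$ we argue as follows. By \eqref{A8} and \eqref{A9}, $\gamma\le\frac32\alpha(R)<3$ on $[r_1,R]$. The function $Y(r)=(\omega(r)-2)X(r)=3\mu+z-2$ satisfies $\dot Y=(3-\gamma)(z-\mu)>0$, so $Y\le1-3X$. By \eqref{A9},
\[
 \dot z=-\frac{zY}{X(r)}\ge-\tfrac12(1-3X)\,\dot\alpha\qquad\text{on }[r_1,R].
\]
As $z(r_1)\ge\frac23$ by \eqref{A5}, integration gives
\[
 t\ge\frac23-\frac{(1-3X)(1-X)}{4X}\ge\frac23-\frac7{120}>\frac35 .
\]
In both subcases $4M_*^2>\frac35\cdot\frac49>\frac29$. This proves Proposition~\ref{star}.

\section{Local existence for the hard phase}\label{app:local}

We prove Lemma~\ref{local} in null coordinates $(\bar u,v)$, in which the equations are semilinear. Let $R_1=R(0)$. Label the ingoing rays from the initial cone by their initial radius $v\le R_1$, and label the outgoing cones so that the center is $v=\bar u$. Label the rays which start on the surface so that the surface is $v=R_1+\bar u$. Any solution can be written in these coordinates, since $F$ is Lipschitz in $r$ and the surface is transversal to the ingoing rays. Equations \eqref{hardeq} keep their form, with $L=\pa_{\bar u}$ and a different normalization of $G$.

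\subsection{The region $v\le R_1$}
We take $r_v$ and $f$ as unknowns. On each cone they determine $r=\int_{\bar u}^vr_v\,dv$, then $\psi$, and then $G$ and $F$ by \eqref{hardeq}, with $G=2r_v$ at the center. The evolution equations are $\pa_{\bar u}r_v=-\frac12F_r\,r_v$ and \eqref{feq}. We have
\[
 \psi=r^{-2}\int_0^rrf\,dr,\qquad F_r=r^{-2}\int_0^rr^2G\big((1-r^2)\psi^2-2\big)dr .
\]
So the right sides are bounded Lipschitz functions of $(r_v,f)\in C^0\times L^\infty$, as long as $\frac12\le r_v\le2$ and $f$ is bounded. The contraction principle gives a unique solution, for a time depending only on $M$ and $\|f(0,\cdot)\|_{L^\infty}$.

The normalization of $G$ gives $r_{\bar u}=-F/2$. Define $h$ from its data by $h_{\bar u}=\frac12F_r\theta$. Since $\pa_{\bar u}(fr_v)=\pa_v(\frac12F_r\theta)$, we have $h_r=f$, and $\phi=r^{-1}\int_0^rh\,dr$ solves \eqref{hardeq}. As $F_{rr}$ is bounded, $r_v$ is Lipschitz. By Lemma~\ref{lip}, the functions $r$, $m$, $\phi$, $r_{\bar u}$ and $\phi_{\bar u}$ are Lipschitz along $v=R_1$.

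\subsection{The region $R_1\le v\le R_1+\bar u$}
Here $r$ is bounded below. With $F=-2r_{\bar u}$ and $G=F/x$, the equations \eqref{hardeq} are equivalent to
\[
 r\,r_{\bar uv}=\frac{2m/r-r^2}{x}\,r_{\bar u}r_v,\qquad r\phi_{\bar uv}=-r_{\bar u}\phi_v-r_v\phi_{\bar u},\qquad 2m_v=r^2\Big(r_v+\frac{x\phi_v^2}{r_v}\Big).
\]
The last two conditions in \eqref{bc} become
\[
 \phi_v=\phi_{\bar u},\qquad r_v=-\frac{x\,\phi_{\bar u}^2}{r_{\bar u}}\qquad\text{on }v=R_1+\bar u .
\]
At the corner, $x$, $-r_{\bar u}$ and $\phi_{\bar u}$ are bounded above and below in terms of the quantities in the lemma.

We iterate as follows. First update $(r,m,\phi,r_{\bar u},\phi_{\bar u})$ by integrating in $v$ from $v=R_1$. Then update $(r_v,\phi_v)$ by integrating in $\bar u$ from the surface, where they are smooth functions of the first group. For $\bar u\le\delta$ all integrations are over intervals of length at most $\delta$. So for small $\delta$ the iteration preserves a bounded set of Lipschitz functions close to the corner values, and it is a contraction in the supremum norm. This gives a unique Lipschitz solution.

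The two traces of $\theta$ on $v=R_1$ solve the same equation $L\theta=\frac12F_r\theta-L\phi$. They agree at the corner, because the data have $\sigma=1$ there. Hence $h$ is Lipschitz across $v=R_1$. Finally we reparametrize the cones so that $G=1$ on the surface, which changes the time of existence by a bounded factor. This proves Lemma~\ref{local}.

\end{document}
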